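# Beyond the Lax–Phillips exponent: counting common perpendiculars and lattice points in hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parkkonen and Paulin found the asymptotic number of common perpendiculars of length at most $t$ between a totally geodesic submanifold and a cusp neighbourhood in a hyperbolic $n$-manifold of finite volume. We give an expansion of this count with an explicit error exponent depending on no spectral gap. For $n\ge6$ the exponent is strictly smaller than the Lax–Phillips exponent $n-2+\frac2{n+1}$. The same argument gives a power saving over the Lax–Phillips bound in the hyperbolic lattice point problem, for every lattice and every pair of points in dimension $n\ge 6$.

## 1. Introduction

Let $M=\Gamma\backslash\mathbb H^n$ be a connected hyperbolic manifold of finite volume, with $n\ge2$, and let $\mathcal H$ be a cusp neighbourhood. Let $C$ be a complete connected immersed totally geodesic submanifold of finite volume and dimension $0\le k<n$. Let $\mathcal N(t)$ be the number, with multiplicity, of common perpendiculars between $C$ and $\partial\mathcal H$ of length at most $t$. Parkkonen and Paulin [PP1] proved

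$$\mathcal N(t)\sim\frac{\operatorname{Vol}(\mathbb S^{n-k-1})\operatorname{Vol}(\mathcal H)\operatorname{Vol}(C)}{\operatorname{Vol}(\mathbb S^{n-1})\operatorname{Vol}(M)}\,e^{(n-1)t}.\tag{1}$$

### Previous results

Formula (1) also follows from work of Oh and Shah [OS]. It was extended to convex sets in variable curvature in [PP2], where exponential mixing gives an error $O(e^{(n-1-\kappa)t})$ with an unspecified $\kappa>0$. For $n=2$, Good [G] obtained the error $O(e^{2t/3})$ after subtracting the terms due to small eigenvalues. See also [BNRW] for $k=0$, where an extension to higher dimensions is indicated.

The benchmark for such problems is the exponent

$$n-2+\frac2{n+1}$$

obtained by Lax and Phillips [LP] and Levitan [Le] for counting orbit points in a ball. For $n=2$ it is Selberg's $2/3$. To my knowledge it has not been improved, in any dimension, for a general lattice and prescribed points; see the introduction of [CD]. The known improvements either use arithmetic structure, as in [CCLR], or hold for almost every base point, as in the square-root bounds of Chatzakos–Dimakis [CD] and Voskou [V].

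### New results

Put

$$\Theta(\beta)=n-2+\frac{2-\beta}{n+1-\beta},\qquad g_n=\frac{(n-3)(n-5)}{2(n-2)(n+1)},\qquad c_k(s)=\pi^{k/2}\frac{\Gamma(\frac{s-k+1}2)}{\Gamma(\frac{s+1}2)}.$$

The function $\Theta$ is strictly decreasing, and $\Theta(0)$ is the Lax–Phillips exponent.

Let $E(z,s)=\sum_B e^{-s\operatorname{dist}(z,\partial B)}$ be the Eisenstein series of $\mathcal H$. Here $B$ runs over the horoballs lifting $\mathcal H$, and distances are negative inside $B$. Let $n-1=s_0>s_1>\cdots$ be its finitely many poles in $\operatorname{Re}s>\frac{n-1}2$, with residues $u_j(z)$.

**Theorem 1.** *If $n\le5$, let $\beta=0$. If $n\ge6$, let $\beta=g_n$, except that $\beta=g_n/(n-4)$ when $C$ is noncompact and $n\le8$. Then for every $\varepsilon>0$,*

$$\mathcal N(t)=\sum_{s_j>n-2}\frac{\int_Cu_j}{s_j\,c_k(s_j)}\,e^{s_jt}+O\big(e^{(\Theta(\beta)+\varepsilon)t}\big).$$

Since $u_0=(n-1)\operatorname{Vol}(\mathcal H)/\operatorname{Vol}(M)$, the leading term is (1).

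**Theorem 2.** *Let $n\ge6$ and let $\Gamma$ be any lattice of isometries of $\mathbb H^n$. Let $(\phi_j)$ be a real orthonormal basis of the $L^2$ eigenfunctions with eigenvalues $s_j(n-1-s_j)$, $s_j>\frac{n-1}2$. For all $z_1,z_2\in\mathbb H^n$ and $\varepsilon>0$,*

$$\#\{\gamma\in\Gamma:\operatorname{dist}(z_1,\gamma z_2)\le t\}=\sum_j\frac{\pi^{\frac{n-1}2}\Gamma(s_j-\frac{n-1}2)}{\Gamma(s_j+1)}\phi_j(z_1)\phi_j(z_2)e^{s_jt}+O\big(e^{(\Theta(g_n)+\varepsilon)t}\big).$$

For large $n$ the exponent drops from $n-2+\frac{2+o(1)}n$ to $n-2+\frac{3/2+o(1)}n$. For $n\le5$ we reach the Lax–Phillips exponent but do not beat it.

No exponent below $n-2$ can hold in general. For Theorem 2 this is due to Phillips and Rudnick [PR], and their argument applies to Theorem 1. Take $\Gamma$ torsion-free of finite index in $O^+(n,1;\mathbb Z)$, let $C$ be the point $(1,0,\dots,0)$, and define $\mathcal H$ by an integer null vector. All lengths are then logarithms of integers, so $\mathcal N$ has jumps of size $\gg e^{(n-2)t}$ for arbitrarily large $t$.

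### Method

Spectral theory handles all frequencies except those near the critical one (§3). For these, we cut each perpendicular at an intermediate point and thicken along stable leaves, following Margulis and [PP2]. This gives a pairing of two functions on $T^1M$, one of which has small support. Cauchy–Schwarz would recover the Lax–Phillips exponent. We use Hölder's inequality instead (§5).

The main new input is a fourth moment estimate on the light cone (§4). It rests on the fact that a well-spaced subset of a sphere has few nearly concyclic quadruples. We prove this with Bourgain–Demeter decoupling [BD] and a splitting into high and low frequencies in the spirit of Guth–Solomon–Wang [GSW].

## 2. Set-up

Write $d=n-1$, $X=e^{dt}$ and $e(x)=e^{2\pi ix}$. The notation $F\lessapprox G$ means $F\ll_\varepsilon X^\varepsilon G$ for every $\varepsilon>0$. Constants may depend on the geometric data, and $A$ denotes an arbitrarily large exponent.

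On $\mathbb R^{n+1}$ let $\langle x,x'\rangle=x_0x_0'-\sum_{i\ge1}x_ix_i'$ and $q(x)=\langle x,x\rangle$. Then $\mathbb H^n=\{q=1,\ x_0>0\}$, and $\mathcal V=\{q=0,\ x_0>0\}$ is the light cone.

A lift of $C$ is $\tilde C=\mathbb H^n\cap W$, with $W$ a subspace of dimension $k+1$. Let $\Gamma_C$ be its stabiliser. We may assume $C=\Gamma_C\backslash\tilde C$, since passing to a finite cover of $C$ multiplies both sides of Theorem 1 by the degree. We treat two cases together.

* **Cusp case.** The lifts of $\mathcal H$ are the horoballs $\{z:\langle v,z\rangle<1\}$, where $v$ runs over a $\Gamma$-orbit $\Lambda\subset\mathcal V$.
* **Point case.** Here $\tilde C=\{z_1\}$ and $\Lambda=2\Gamma z_2$. By Selberg's lemma and summation over cosets, we may assume that $\Gamma$ is torsion-free.

Each $v\in\Lambda\setminus W$ can be written as

$$v=A_vz_v+B_v\nu_v,\tag2$$

where $(z_v,\nu_v)$ is in the unit normal bundle $\nu^1\tilde C$. We have $A_v=B_v=e^{\ell(v)}$ in the cusp case, and $(A_v,B_v)=(2\cosh\ell(v),2\sinh\ell(v))$ in the point case. The number $\ell(v)$ is the length of the corresponding perpendicular. So we must count the $v\in\Gamma_C\backslash(\Lambda\setminus W)$ with $\ell(v)\le t$.

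### Geometric facts

**(G1)** *Move any $z\in\mathbb H^n$ to $(1,0,\dots,0)$, and write the $v\in\Lambda$ with $\langle v,z\rangle\asymp R\ge1$ as $v_0(1,x_v)$. Then $0\le1-|x_v|\ll R^{-2}$, and each ball of radius $1/R$ contains $O(1)$ of the $x_v$. In particular there are $O(R^d)$ such $v$. The constants do not depend on $z$.*

Indeed, $\langle v,v'\rangle=v_0v_0'(1-x_v\cdot x_{v'})$. In the cusp case this is at least $2$ for $v\ne v'$, because the horoballs are disjoint. In the point case, $|x_v-x_{v'}|\ll1/R$ forces the two orbit points to be at bounded distance, and the orbit is uniformly discrete.

Choose disjoint neighbourhoods of all the cusps. Let $y(z)$ be the exponential of the depth of $z$ in these neighbourhoods, and $1$ outside them. Shrinking $\mathcal H$ only translates $t$. We may therefore assume that $\mathcal H$ is one of these neighbourhoods and that $C$ meets them only in its own cusps. If $C$ is compact, as it is for $k\le1$, then $y=1$ on $C$. The standard structure of cusps gives the following.

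**(G2)** *In the cusp case, $\langle v,z\rangle\ge1$ for $z\in\tilde C$ and $v\in\Lambda\setminus W$. The set $\Lambda\cap W$ consists of finitely many $\Gamma_C$-orbits, which correspond to cusps of $C$.*

**(G3)** *For $Y\ge1$, $\operatorname{Vol}\{z\in C:y(z)\ge Y\}\ll1/Y$.*

**(G4)** *For $z\in\tilde C$ and $r\ll1$, the ball $B(z,r)$ meets $O((1+ry(z))^{d-1})$ lifts of $C$.*

To see (G3) and (G4), suppose $k\ge2$ and put a cusp at infinity in the upper half-space. The lifts entering its horoball are vertical half-spaces over finitely many lattice orbits of rational affine $(k-1)$-planes of $\mathbb R^d$. This gives the stronger bounds $Y^{1-k}$ and $(1+ry)^{d-k+1}$.

### Smoothing

For $0\le\beta<\frac12$ define $T$ and $T_1$ by

$$X=T^{d+2-\beta},\qquad T_1=T^{1-\beta/d}.$$

Then $T\le e^t$ and

$$e^{\Theta(\beta)t}=X/T=X^{1/2}T^{(d-\beta)/2}=X^{1/2}T_1^{d/2}.\tag3$$

Take $\varphi,\varphi_1\in C_c^\infty(-1,1)$ of integral $1$. We require that $\varphi\ge0$ and that the moments of $\varphi_1$ of orders $1,\dots,A_0$ vanish, where $A_0$ is large in terms of $\varepsilon$. Set

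$$f(x)=\int\mathbf 1_{x\le1+u/T}\,\varphi(u)\,du,\qquad f_1(x)=\int f(x-u/T_1)\varphi_1(u)\,du,\qquad f_2=f-f_1.$$

If $\beta=0$, take instead $f_1=f$ and $f_2=0$. The function $f_2$ is bounded, is $O(T)$-Lipschitz, and is supported in $|x-1|\le2/T_1$.

Write $\tilde f(s)=\int_0^\infty f(x)x^{s-1}dx$. In closed vertical strips in $\operatorname{Re}s>0$,

$$\tilde f\ll\frac{(1+|s|/T)^{-A}}{|s|},\qquad\tilde f_1\ll\frac{(1+|s|/T_1)^{-A}}{|s|},\qquad\tilde f_2\ll\frac{(1+|s|/T)^{-A}}{T_1+|s|}.\tag4$$

For fixed $s$ we have $\tilde f_1(s)=1/s+O(1/T)$ and $\tilde f_2(s)=O(1/T)$.

Fix a smooth function $\rho_0$ with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. On $C$ define $\chi=\rho_0(y/T)$ and $\chi_0=\rho_0(y/T^\beta)$. Their derivatives are bounded uniformly in $T$. For a function $\omega$ on $C$ put

$$\Sigma(\omega,f)=\sum_{v\in\Gamma_C\backslash(\Lambda\setminus W)}\omega(z_v)f(e^{\ell(v)-t}).$$

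Let $\mathcal M(t)$ be the main term in the relevant theorem. We have $\mathbf 1_{x\le1-1/T}\le f\le\mathbf 1_{x\le1+1/T}$ and $\mathcal M'(t)\ll X$. So it suffices to prove $|\Sigma(1,f)-\mathcal M(t)|\lessapprox X/T$.

## 3. The spectral part

**Proposition 3.** *For $n\ge2$ and $0\le\beta<\frac12$,*

$$|\Sigma(1,f)-\mathcal M(t)-\Sigma(\chi_0,f_2)|\lessapprox X/T.$$

### Proof in the cusp case

We use the following standard facts [La, Mü].

* In $\operatorname{Re}s\ge d/2$ the only poles of $E$ are the $s_j$. They are real and simple, and $u_j\ll y^{d-s_j}$.
* Bessel's inequality holds: $\int_{\mathbb R}|\int_M\phi\,E(\cdot,\frac d2+ir)|^2dr\ll\|\phi\|_2^2$ for $\phi\in C_c(M)$.
* For $h\in C_c^\infty(0,\infty)$, the contour in $\int\tilde h(s)E(z,s)\,ds$ may be moved from $\operatorname{Re}s>d$ to $\operatorname{Re}s=d/2$, picking up the residues.

Let $\sigma=d+1/t$, and for $z\in\tilde C$ put $E^\flat(z,s)=\sum_{v\in\Lambda\setminus W}\langle v,z\rangle^{-s}$. By (G1) and (G2), $E^\flat(z,\sigma)\ll t$ uniformly. Define

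$$\Pi(\omega,f)=\frac1{2\pi i}\int_{(\sigma)}\frac{\tilde f(s)e^{st}}{c_k(s)}\int_C\omega(z)E^\flat(z,s)\,dz\,ds.$$

On $\tilde C$ we have $\langle v,z\rangle=e^{\ell(v)}\cosh\operatorname{dist}(z,z_v)$, and $\int_{\tilde C}\cosh^{-s}\operatorname{dist}(z,z_v)\,dz=c_k(s)$. Unfolding and Mellin inversion give $\Pi(1,f)=\Sigma(1,f)$, and likewise for $f_2$. Hence

$$\begin{aligned}\Sigma(1,f)-\Sigma(\chi_0,f_2)={}&\Pi(1-\chi,f)+\big[\Sigma(1-\chi_0,f_2)-\Pi(1-\chi_0,f_2)\big]\\&+\Pi(\chi,f_1)+\Pi(\chi-\chi_0,f_2).\end{aligned}\tag5$$

**The first line of (5).** It vanishes if $C$ is compact. Otherwise let $(\omega,Y)$ be $(1-\chi,T)$ or $(1-\chi_0,T^\beta)$. For a small fixed $c>0$ put

$$I_v=\int_{\tilde C\cap\{y\ge cY\}}\cosh^{-\sigma}\operatorname{dist}(z,z_v)\,dz.$$

Then $\omega(z_v)\ll I_v$, and on $\operatorname{Re}s=\sigma$,

$$\int_{\tilde C}\omega(z)\cosh^{-s}\operatorname{dist}(z,z_v)\,dz=c_k(s)\omega(z_v)+O(|s|^{-k/2-1}I_v).$$

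To see this, apply a partition of unity by unit balls to $\omega-\omega(z_v)$. The phase $\log\cosh\operatorname{dist}(z,z_v)$ has one critical point, which is nondegenerate, and the amplitude vanishes there. Use stationary phase near this point and integration by parts on the other balls.

By unfolding and (G3), $\sum_ve^{-\sigma\ell(v)}I_v\ll t/Y$. Also $|c_k(s)|\asymp|s|^{-k/2}$. By (4), the first term of (5) is therefore $\lessapprox X/T$. The bracket is

$$\lessapprox XT^{-\beta}\int_{(\sigma)}|\tilde f_2(s)|\frac{|ds|}{|s|}\lessapprox\frac X{T^\beta T_1}\le\frac XT.$$

**The second line of (5).** Let $\omega$ be $\chi$ or $\chi-\chi_0$. We first replace $E^\flat$ by $E$. By (G2), $\int_C\omega(E-E^\flat)$ unfolds to finitely many integrals $\int_0^\infty\eta^{s-k}b(\eta)\,d\eta$, which occur only if $k\ge2$. Here $b$ vanishes for $\eta>3T$, and all $(\eta\partial_\eta)^jb$ are bounded. These integrals are holomorphic for $\operatorname{Re}s>k-1$ and are $O(t|s|^{-A})$ on $\operatorname{Re}s=k-1+1/t$. The replacement thus costs $O(te^{(k-1)t})\lessapprox X/T$.

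Next we need a period bound of Kuznecov type. For $L\ge1$,

$$\int_{-L}^L\Big|\int_C\omega E(\cdot,\tfrac d2+ir)\Big|^2dr\ll L^{n-k}\int_C\omega\,(1+y/L)^{d-1}\lessapprox L^{n-k}\Big(\int_C\omega+\frac{T^{d-2}}{L^{d-1}}\Big).\tag6$$

To prove it, convolve the measure $\omega\,dz$ with a nonnegative radial kernel on $\mathbb H^n$ of mass $1$, radius $c/L$ and size $O(L^n)$. For small $c$, the Selberg transform of the kernel is at least $\frac12$ for $|r|\le L$. By (G4), the squared $L^2$ norm of the convolution is bounded by the middle expression. Now apply Bessel's inequality, and then (G3).

Move the contour to $\operatorname{Re}s=d/2$. This is justified by smoothly truncating the inverse Mellin transform of $\tilde f_i(s)e^{st}/c_k(s)$ and passing to the limit using (6). By Cauchy–Schwarz, the range $|s|\asymp L$ of the new integral is

$$\lessapprox X^{1/2}\Big(L^{d/2}\Big(\int_C\omega\Big)^{1/2}+L^{1/2}T^{(d-2)/2}\Big)$$

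times $(1+L/T_1)^{-A}$ for $f_1$, or times $(1+L/T)^{-A}$ for $f_2$. Since $\int_C(\chi-\chi_0)\ll T^{-\beta}$, the total is

$$\lessapprox X^{1/2}\big(T_1^{d/2}+T^{(d-\beta)/2}+T^{(d-1)/2}\big)\ll X/T.$$

It remains to treat the residues. By (G3), a pole $s_j\le d-1$ contributes $\lessapprox e^{s_jt}T^{d-1-s_j}\le e^{(d-1)t}\le X/T$. If $s_j>d-1$, then $u_j$ is integrable on $C$, and

$$e^{s_jt}\int_C(1-\chi)|u_j|\ll e^{s_jt}T^{d-1-s_j}\le X/T.$$

With the values of $\tilde f_1(s_j)$ and $\tilde f_2(s_j)$, the residues sum to $\mathcal M(t)+O(X^{1+\varepsilon}/T)$. ∎

### Proof in the point case

Here $\chi_0=1$, and we evaluate $\Sigma(1,f_1)$ by the pre-trace formula. The kernel $f_1(e^{\operatorname{dist}-t})$ is a smooth average of indicators of balls of radius $\rho=t+\log(1+u/T+u'/T_1)$. The Selberg transform of such a ball is

$$h_\rho(s)=\frac{\pi^{d/2}e^{d\rho/2}}{\Gamma(d/2+1)}\int_{-\rho}^\rho\big[(1-e^{x-\rho})(1-e^{-x-\rho})\big]^{d/2}e^{(s-d/2)x}dx.$$

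For fixed $s\in(d/2,d]$, the substitution $x=\rho-w$ gives

$$h_\rho(s)=\frac{\pi^{d/2}\Gamma(s-d/2)}{\Gamma(s+1)}e^{s\rho}+O\big(\rho e^{(s-2)\rho}+\rho e^{d\rho/2}\big).$$

So the small eigenvalues contribute $\mathcal M(t)+O(X^{1+\varepsilon}/T)$.

For $s=d/2+ir$, split the integral smoothly near $0$ and substitute $x=\pm(\rho-w)$. This gives $h_\rho=e^{d\rho/2}\sum_\pm e^{\pm ir\rho}b_\pm(r,\rho)$, with $\partial_\rho^jb_\pm\ll_j\rho(1+|r|)^{-d/2-1}$. Averaging in $\rho$ gains a factor $(1+|r|/T_1)^{-A}$. By the local Weyl law, the spectral mass of $|r|\le L$ at a fixed point is $O(L^n)$, including the continuous spectrum. The remaining spectrum therefore contributes $\lessapprox X^{1/2}T_1^{d/2}=X/T$. ∎

Taking $\beta=0$ proves both counting formulas with exponent $\Theta(0)$. In particular it proves Theorem 1 for $n\le5$. For general $\beta$ we have $T_1\le X^{1/(d+2)}$, so it also gives

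$$\#\{v\in\Gamma_C\backslash(\Lambda\setminus W):|\ell(v)-t|\ll1/T_1\}\lessapprox X/T_1.\tag7$$

## 4. A fourth moment estimate on the light cone

No group appears in this section, and $\lessapprox$ allows a factor $N^\varepsilon$.

**Proposition 4.** *Let $d\ge5$, $N=R^d$, $2\le R\le U\le\min(R^2,L)$ and $L\le N$. Let $V$ be a set of vectors $v=a_v(1,x_v)\in\mathbb R^{d+2}$ with $a_v\asymp1$ and $0\le1-|x_v|\ll R^{-2}$. Assume that each ball of radius $1/R$ contains $O(1)$ of the $x_v$.*

*Let the functions $\psi_v$ lie in a bounded subset of the Schwartz space and have Fourier support in $\Omega=\{\frac12\le|\lambda|\le2\}$. Then for every compact $K\subset\mathcal V$, with the invariant measure,*

$$\int_K\Big|\sum_{v\in V}\psi_v\big(L(\langle v,w\rangle-1)\big)\Big|^4dw\lessapprox\Big(\frac NL\Big)^3\mathcal G(L),$$

*where*

$$\mathcal G(L)=\frac N{U^{d-1}}+\frac{U^{1+2/d}}{R^2}+R\Big(\frac UL\Big)^{(d-3)/2}+\frac N{L^{d/2-1}}+\frac LN.$$

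By splitting $V$ into $O(1)$ subsets, we may assume that the $x_v$ are $A_1/R$-separated, with $A_1$ a large constant. We may also assume that the $\psi_v$ are real.

Let $h,\theta\ge1/R$. For an affine $2$-plane $P_2$, an affine hyperplane $P'$ and a ball $B$ of radius $\theta$ in $\mathbb R^{d+1}$,

$$\#\{v:\operatorname{dist}(x_v,P_2)\le h\}\ll Nh^{d-1},\tag8$$

$$\#\{v:x_v\in B,\ \operatorname{dist}(x_v,P')\le h\}\ll N\theta^{d-2}h.\tag9$$

Both follow by comparison with the measure on $\mathbb S^d$. For (8), the projection of this measure to $\mathbb R^{d-1}$ has bounded density. For (9), project to a $(d-2)$-dimensional subspace parallel to $P'$ and apply Archimedes' theorem to the fibres, which are $2$-spheres. Separation also gives

$$\sum_{v'\ne v}|x_v-x_{v'}|^{-j}\ll N\qquad(0\le j\le3).\tag{10}$$

### An energy estimate

Fix $\phi$ such that $\hat\phi$ is smooth, even, nonnegative, supported in $\frac18\le|\lambda|\le8$, and at least $1$ on $\frac14\le|\lambda|\le4$. For a ball $B$ of radius $\theta$, with $1/R\le\theta\ll1$, let $V_B=\{v:x_v\in B\}$ and

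$$G_B(w)=\sum_{v\in V_B}\phi(\langle v,w\rangle)=\int e(\langle\xi,w\rangle)\,dm_B(\xi).$$

Here $m_B$ is the sum over $v\in V_B$ of the images of $\hat\phi(\lambda)d\lambda$ under $\lambda\mapsto\lambda v$.

**Lemma 5.** *With Lebesgue measure on $\mathbb R^{d+2}$,*

$$\int_{|w|\le U}|G_B|^4\lessapprox\theta^3|V_B|N^2\big(N+U^{d+2/d}R^{-2}\big).$$

*Proof.* Consider a dyadic shell $|w|\asymp H\le U$, replaced by the unit ball when $H=1$. On it,

$$|G_B|\ll\theta^3N/\min(H,R).\tag{11}$$

For $H\ll1$ this follows from $|V_B|\ll\theta^dN$. Otherwise write $w=(w_0,w')$. If $|w'|\le|w|/4$, then $|\langle v,w\rangle|\gg H$ for all $v$, and we use the decay of $\phi$. If not, apply (9) to slabs orthogonal to $w'$.

A ball of radius $1/H$ has $m_B$-measure $O(H^{-1}(1+R/H)^d)$. By Plancherel,

$$\int_{|w|\le H}|G_B|^2\ll H^{d+1}|V_B|(1+R/H)^d.$$

Together with (11), this shows that a shell with $H\le R$ contributes $O(\theta^3|V_B|N^3)$.

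Now let $R<H\le U$ and $p=2+4/d$. Partition $\mathbb S^d$ into cells $S$ comparable to caps of radius $H^{-1/2}$. Decoupling for the cone in $\mathbb R^{d+2}$ [BD, Theorem 1.2] states the following. If each $F_S$ has Fourier support within $O(1/H)$ of $\{\lambda(1,x):|\lambda|\asymp1,\ x\in S\}$, then

$$\Big\|\sum_SF_S\Big\|_p\ll_\varepsilon H^\varepsilon\Big(\sum_S\|F_S\|_p^2\Big)^{1/2}.$$

Split $V_B=\bigsqcup V_S$ and $G_B=\sum G_S$ according to the cell containing $x_v/|x_v|$. Take $F_S=G_S\,\Phi(\cdot/H)$, where $\Phi$ is Schwartz, has compact Fourier support, and satisfies $|\Phi|\ge1$ on the unit ball. The support condition holds because $R^{-2}\le1/H$. There are $O(H^{d/2})$ cells, so Hölder's inequality gives

$$\int_{|w|\le H}|G_B|^p\lessapprox H\sum_S\|F_S\|_p^p.\tag{12}$$

Fix $S$ and rotate it to the north pole. For $v\in V_S$ write $x_v=(H^{-1/2}x_v^\sharp,\,1-x_v^*/H)$, where $x_v^\sharp\in\mathbb R^d$ and $x_v^*\in\mathbb R$ are bounded. The $x_v^\sharp$ are $\gg1/r$ apart, where $r=RH^{-1/2}\ge1$. Use the coordinates

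$$b=w_0-w_n,\qquad\eta=H^{-1/2}(w_1,\dots,w_d),\qquad c=w_n/H.$$

Then $dw=H^{1+d/2}\,db\,d\eta\,dc$ and $G_S=\sum_v\phi(a_v(b-x_v^\sharp\cdot\eta+cx_v^*))$.

Fix $c$ and a dyadic range $|\eta|\asymp J$, replaced by $|\eta|\le1$ when $J=1$. On this range,

$$|G_S|\ll\frac{(1+|c|)r^d}{\min(J,r)},\qquad\iint|G_S|^2\,db\,d\eta\ll|V_S|\max(J,r)^d.$$

The first bound counts points in slabs. The second is Plancherel in $b$ followed by the large sieve inequality in $\eta$. Combining them,

$$\iint|G_S|^p\,db\,d\eta\ll(1+|c|)\,|V_S|\big(r^{d+4}J^{-4/d}+J^dr^{4-4/d}\big).$$

The weight $\Phi(w/H)$ decays rapidly outside $|c|\ll1$ and $J\ll H^{1/2}$. Hence

$$\|F_S\|_p^p\ll H^{1+d/2}|V_S|\big(r^{d+4}+H^{d/2}r^{4-4/d}\big).$$

By (12),

$$\int_{|w|\le H}|G_B|^p\lessapprox|V_B|\big(R^{d+4}+R^{4-4/d}H^{d+2/d}\big).$$

On the shell, (11) gives $|G_B|^{4-p}\ll\theta^3N^2R^{-6+4/d}$. So the shell contributes

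$$\lessapprox\theta^3|V_B|N^2\big(R^{d-2+4/d}+H^{d+2/d}R^{-2}\big).$$

Summing over $H$ proves the lemma. ∎

### Nearly dependent quadruples

Call $\mathbf v=(v_1,\dots,v_4)\in V^4$ *proper* if it contains at least three distinct vectors. Write $x_i=x_{v_i}$. We order a proper quadruple so that

$$\theta=|x_1-x_2|\ \text{ is its diameter},\qquad0<\zeta=|x_1-x_3|\le|x_2-x_3|.$$

Put $\Delta(\mathbf v)=\min_{\lambda\in\Omega^4}|\sum\lambda_iv_i|$.

**Lemma 6.** *Summing over proper quadruples,*

$$\sum_{\Delta(\mathbf v)\le1/U}\theta^{-3}\zeta^{-1}\lessapprox N^3\big(NU^{1-d}+U^{1+2/d}R^{-2}\big).$$

*Proof.* Let $\lambda^0$ realise $\Delta(\mathbf v)\le1/U$, and let $\mathbf e_i$ be the standard basis of $\mathbb R^4$. For a small constant $c$, consider

$$\lambda=(1+s_0)\lambda^0+s_1\mathbf e_1+s_2\mathbf e_2+s_3\big(a_{v_1}^{-1}\mathbf e_1-a_{v_3}^{-1}\mathbf e_3\big),$$

with $|s_0|\le c$, $|s_1|,|s_2|\le c/U$ and $|s_3|\le c/(U\zeta)$. These $\lambda$ fill a set of measure $\gg U^{-3}\zeta^{-1}$, since $|\lambda^0_4|\ge\frac12$. They satisfy $\frac14\le|\lambda_i|\le4$, since $U\zeta\ge1$. They also satisfy $|\sum\lambda_iv_i|\ll1/U$.

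Hence, for any ball $B$,

$$\sum_{\mathbf v\in V_B^4,\ \Delta(\mathbf v)\le1/U}\zeta^{-1}\ll U^3\,m_B^{*4}\{|\xi|\ll1/U\}\ll U^{1-d}\int_{|w|\le U}|G_B|^4.$$

For the last step, majorise the indicator of the ball by a nonnegative function with Fourier support in $|w|\le U$.

For each dyadic $\theta$, choose boundedly overlapping balls $B$ of radius $\asymp\theta$ such that every quadruple of diameter $\asymp\theta$ lies in one of them. Apply Lemma 5 and use $\sum_B|V_B|\ll N$. ∎

### Proof of Proposition 4

The invariant measure on $\mathcal V$ is $\delta(q(w))\,dw$. Choose a nonnegative $\eta\in C_c^\infty(\mathbb R^{d+2}\setminus0)$ equal to $1$ on $K$, and write $\Psi_i(w)=\psi_{v_i}(L(\langle v_i,w\rangle-1))$. The integral is at most $\sum_{\mathbf v}|I(\mathbf v)|$, where

$$I(\mathbf v)=\int_{\mathbb R}J(\tau)\,d\tau,\qquad J(\tau)=\int_{\mathbb R^{d+2}}\Psi_1\Psi_2\Psi_3\Psi_4\;\eta\;e(\tau q)\,dw.$$

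We use the standard bound for a nondegenerate quadratic form $Q$ on $\mathbb R^m$, which is uniform in $\xi$:

$$\Big|\int a(x)e(\tau Q(x)+\xi\cdot x)\,dx\Big|\ll|\tau|^{-m/2}|\det Q|^{-1/2}\|\hat a\|_1.\tag{13}$$

**Quadruples that are not proper.** Suppose only $v$ and $v'$ occur. All the $\Psi_i$ are constant along the subspace $\{w_0=\langle v,w\rangle=\langle v',w\rangle=0\}$. This subspace has dimension at least $d-1$, and $q=-|w|^2$ on it.

Applying (13) along its translates gives $I\ll L^{-1}$ if $v=v'$, and $I\ll L^{-2}|x_v-x_{v'}|^{-1}$ otherwise. By (10) the total is $O((N/L)^2)$. This is the last term of $\mathcal G$.

**A bound for each proper quadruple.** A triangle inscribed in the unit sphere has area at least a quarter of the product of its sides. Our points are within $O(R^{-2})$ of the sphere and $A_1$ is large. So the triangle $x_1x_2x_3$ has area $\gg\theta^2\zeta$. Let $h$ be the distance from $x_4$ to its plane. A linear change of variables gives

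$$\int_{|w|\ll1}|\Psi_1\Psi_2\Psi_3|\ll\frac1{L^3\theta^2\zeta},\qquad\int_{|w|\ll1}|\Psi_1\Psi_2\Psi_3\Psi_4|\ll\frac1{L^4\theta^2\zeta h}.$$

Put $\bar x=(x_1+x_2)/2$, so that $|\bar x|^2\le1-\theta^2/4$. On the space $\{\langle v_1,w\rangle=\langle v_2,w\rangle=0\}$ we have $-q(w)=|w'|^2-(\bar x\cdot w')^2$. Thus $|\det q|\gg\theta^2$ on each of its subspaces.

We apply (13) in two ways. First integrate along the $(d-1)$-dimensional space orthogonal to $v_1,v_2,v_3$, after expanding $\Psi_4$ by Fourier inversion. Then integrate along a $(d-2)$-dimensional space orthogonal to all four vectors. This yields

$$|J(\tau)|\ll\frac1{L^3\theta^3\zeta}\min\Big((1+|\tau|)^{-(d-1)/2},\ \frac{(1+|\tau|)^{-(d-2)/2}}{Lh}\Big).$$

The product of the $\Psi_i$ has Fourier support in $|\xi|\ge L\Delta$. If $L\Delta\ge N^\varepsilon$, integration by parts shows that the range $|\tau|\le cL\Delta$ contributes $O(N^{-10})$. Since $d\ge5$, integrating in $\tau$ gives, in all cases,

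$$|I(\mathbf v)|\lessapprox\frac1{L^3\theta^3\zeta}\min\Big((1+L\Delta)^{-(d-3)/2},\ \frac{(1+L\Delta)^{-(d-4)/2}}{Lh}\Big)+N^{-10}.\tag{14}$$

**Summation.** By Lemma 6, the quadruples with $\Delta\le1/U$ give the first two terms of $\mathcal G$.

Suppose $\Delta>1/U$, and fix $v_1,v_2,v_3$. By (8) there are $O(R)$ choices of $v_4$ with $h\le1/R$. For these, the minima in (14) sum to $O(R(U/L)^{(d-3)/2})$.

For the other choices we use $\Delta\gg h$, which holds because $|\lambda_4|\ge\frac12$. By (8), the minima sum to

$$\ll\sum_{h\text{ dyadic}}Nh^{d-1}(Lh)^{1-d/2}\ll NL^{1-d/2}.$$

Finally, $\sum_{v_1,v_2,v_3}\theta^{-3}\zeta^{-1}\ll N^3$ by (10). This gives the third and fourth terms of $\mathcal G$. ∎

## 5. The critical frequencies

Let $d\ge5$, and let $\beta$ be as in Theorem 1, with $\beta=g_n$ in the point case. By Proposition 3, it remains to prove

$$|\Sigma(\chi_0,f_2)|\lessapprox X/T.\tag{15}$$

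### Step 1. Parameters

Put

$$g=g_n=\frac{(d-2)(d-4)}{2(d-1)(d+2)},\qquad\alpha=\frac d2-1-g,\qquad\mu=\frac{d-2}{2(d-1)},$$

$$N=R^d=T^\alpha,\qquad U=T^\mu,\qquad P=e^t/R.$$

Direct calculation gives

$$(d-1)\mu-\alpha=\frac{2\alpha}d-\Big(1+\frac2d\Big)\mu=\frac d2-1-\alpha=g,\qquad\alpha-1\ge g,$$

$$\frac{(d-3)(1-\mu)}2-\frac\alpha d>\frac{d-5}4+\frac1d>g.$$

Thus $R\le U\le R^2$ and

$$\mathcal G(T)\ll T^{-g}.\tag{16}$$

Also $P^d=T^{d+2-\beta-\alpha}\ge T^{d/2+3}$, so

$$TP^{-2}+P^{-1}+R^{-2}\ll T^{-\beta/d}=T_1/T.\tag{17}$$

### Step 2. Passing to the unit tangent bundle

Identify $T^1\mathbb H^n$ with $\{(p,w)\in\mathcal V^2:\langle p,w\rangle=1\}$ by $(z,\nu)\mapsto(z+\nu,\frac12(z-\nu))$. The base point is $p/2+w$, and the geodesic flow is $(e^sp,e^{-s}w)$.

For fixed $p$, the possible $w$ form a Euclidean $d$-space with $\|w-w'\|^2=2\langle w,w'\rangle$. Liouville measure is proportional to $dp$ times Lebesgue measure on this space.

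Flowing $u=(z,\nu)\in\nu^1\tilde C$ for time $\log P$ gives

$$p_u=P(z+\nu),\qquad w_u=\frac{z-\nu}{2P}.$$

Fix a nonnegative $\kappa\in C_c^\infty(-1,1)$ with $\kappa(0)=1$, and $\kappa_1\in C_c^\infty(\frac12,2)$ equal to $1$ near $1$. For a function $h$ on $\mathbb R$, define a function on $T^1M$ by

$$F_h(p,w)=\sum_{v\in\Lambda}\kappa\Big(\frac{\langle v,p\rangle}{\langle v,w\rangle}\Big)\,\kappa_1\Big(\frac{\langle v,w\rangle}R\Big)\,h\Big(\frac{\langle v,w\rangle}R\Big).$$

By (G1) the sum has $O(N)$ nonzero terms. Put

$$\mathcal S(h)=P^d\int_{\nu^1C}\chi_0(z)\,|F_h(p_u,w_u)|\,du.$$

We claim that

$$|\Sigma(\chi_0,f_2)|\lessapprox\mathcal S(f_2)+X/T.\tag{18}$$

Unfold $\int\chi_0F_{f_2}(p_u,w_u)\,du$. Vectors $v\in W$ do not contribute, since for them the argument of $\kappa$ is $2P^2$. For $v\notin W$, let $a=\operatorname{dist}(z,z_v)$, and let $b$ be the angle between $\nu$ and $\nu_v$ in $W^\perp$. By (2),

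$$\langle v,z\pm\nu\rangle=A_v\cosh a\mp B_v\cos b.$$

On the support of $\kappa$, each of $\cosh a$, $\cos b$ and $B_v/A_v$ is $1+O(P^{-2})$. Therefore

$$\langle v,w_u\rangle/R=e^{\ell(v)-t}\big(1+O(P^{-2})\big),\qquad\chi_0(z)=\chi_0(z_v)+O(P^{-1}).$$

In particular only vectors counted in (7) contribute. For them,

$$\int_{\nu^1\tilde C}\kappa\Big(\frac{\langle v,p_u\rangle}{\langle v,w_u\rangle}\Big)du=J_0\big(1+O(R^{-2})\big),$$

where $J_0\asymp P^{-d}$ is the value for $A_v=B_v$. By homogeneity $J_0$ does not depend on $v$. The error arises only in the point case, where the argument of $\kappa$ changes by $O(P^2e^{-2t})=O(R^{-2})$.

By (17), each such $v$ contributes $J_0\big(\chi_0(z_v)f_2(e^{\ell(v)-t})+O(T_1/T)\big)$. Now (18) follows from (7).

### Step 3. Dyadic frequencies

Up to a constant, the Fourier transform of $f_2(1+\cdot)$ is

$$\lambda^{-1}\hat\varphi(\lambda/T)\big(1-\hat\varphi_1(\lambda/T_1)\big).$$

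Its $L^1$ norm outside $T_1X^{-\varepsilon}\le|\lambda|\le TX^\varepsilon$ is $O(1/T)$, by the vanishing moments of $\varphi_1$ and the decay of $\hat\varphi$. A dyadic partition of unity gives

$$f_2(x)=\sum_Lh_L(x)+O(1/T),\qquad h_L(x)=\psi_L(L(x-1)),$$

where $T_1X^{-\varepsilon}\ll L\ll TX^\varepsilon$. The $\psi_L$ lie in a bounded subset of the Schwartz space and have Fourier support in $\Omega$.

The remainder contributes $O(P^dN/T)=O(X/T)$ to $\mathcal S(f_2)$. It therefore suffices to bound each $\mathcal S(h_L)$. For small $\varepsilon$ we have $U\le L\le N$.

Let $F^*$ be the supremum of $|F_{h_L}|$ over the ball of radius $O(1/L)$ around a point of $T^1\mathbb H^n$. We claim that

$$\|F^*\|_{L^4(T^1M)}^4\lessapprox(N/L)^3\,\mathcal G(L).\tag{19}$$

Averaging over unit balls preserves integrals on $M$, and $M$ has finite volume. So it suffices to prove this bound over $T^1B(z,1)\subset T^1\mathbb H^n$, uniformly in $z$.

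Move $z$ to $(1,0,\dots,0)$. The relevant vectors of $R^{-1}\Lambda$ form a set $V$ as in Proposition 4, uniformly in $z$ by (G1). The weights $\kappa\kappa_1$ are smooth functions of $(p,w)\in\mathbb R^{2n+2}$ with uniformly bounded derivatives. After a fixed cutoff, expand them in Fourier series. This gives

$$|F_{h_L}(p,w)|\ll\sum_{j\in\mathbb Z^{2n+2}}(1+|j|)^{-A}|F_j(w)|,\qquad F_j(w)=\sum_{v\in V}c_{v,j}\,\psi_L\big(L(\langle v,w\rangle-1)\big),$$

with $|c_{v,j}|\le1$.

By Sobolev's inequality, $\sup_{|\xi|\ll1}|F_j(w+\xi/L)|^4$ is bounded by finitely many integrals of $|\partial_\xi^aF_j(w+\xi/L)|^4$ over bounded $\xi\in\mathbb R^{n+1}$. For fixed $\xi$, each derivative is a sum of the form treated in Proposition 4. This proves (19).

### Step 4. Thickening the normal bundle

For $u$ normal to a lift of $C$, let

$$\mathcal B(u)=\{(e^sp_u,w)\in T^1\mathbb H^n:\ |s|\le1/L,\ \|w-e^{-s}w_u\|\le1/L\}.$$

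This set lies within $O(1/L)$ of $(p_u,w_u)$. For $u\in\nu^1\tilde C$ these sets are disjoint. In the coordinates $p=e^\ell(z+\nu)$, the measure $dp$ is proportional to $e^{d\ell}d\ell\,du$. So thickening multiplies the measure of a subset of $\nu^1\tilde C$ by a factor

$$m\asymp P^dL^{-d-1}.$$

For dyadic $1\le Y\le3T^\beta$, let $\mathcal U_Y$ be the set of $u\in\nu^1\tilde C$ with $Y\le y(z)<2Y$. Let $\mathfrak m_Y$ be the function on $T^1M$ that counts preimages in $\Gamma_C\backslash\bigcup_{u\in\mathcal U_Y}\mathcal B(u)$. Put $D=P/L$.

**Lemma 7.** *We have*

$$\|\mathfrak m_Y\|_1\ll\frac mY,\qquad\|\mathfrak m_Y\|_2^2\ll\frac mY\big(1+\min(1,D)Y\big)^{d-1}\Big(1+\frac{D^d}L\Big).$$

*Proof.* The first bound is (G3).

For $u=(z,\nu)\in\mathcal U_Y$, let $\mathfrak n(u)$ be the number of lifts $C'=\gamma\tilde C$ for which some $u'=(z',\nu')\in\gamma\mathcal U_Y$ has $\mathcal B(u')\cap\mathcal B(u)\ne\emptyset$. Then

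$$\|\mathfrak m_Y\|_2^2\ll m\int_{\Gamma_C\backslash\mathcal U_Y}\mathfrak n(u)\,du.$$

For such a pair, $z'+\nu'=e^s(z+\nu)$ with $|s|\le2/L$, and $\langle z-\nu,z'-\nu'\rangle\ll D^2$. Hence

$$\cosh\operatorname{dist}(z,z')=\cosh s+\tfrac14\langle z-\nu,z'-\nu'\rangle=1+O(D^2).$$

If $D\le1$, then (G4) gives $\mathfrak n(u)\ll(1+DY)^{d-1}$, which suffices.

Let $D>1$. We bound the integral of $\mathfrak n$ over those $u\in\mathcal U_Y$ based in a unit ball $B(z_0,1)\subset\tilde C$. Lifts at bounded distance from $z_0$ contribute $O(Y^{d-1})$, by (G4).

Consider the lifts at distance $\rho\in[j,j+1]$ from $z_0$, where $j$ is large. Only $j\le2\log D+O(1)$ can occur. Since

$$\sinh\operatorname{dist}(z,C')\ge|\langle z,\nu'\rangle|=|\cosh\operatorname{dist}(z,z')-e^s|,$$

the point $z'$ lies in $B(z_0,j+O(1))$. This ball is covered by $O(e^{dj})$ unit balls, and $y(z')<2Y$. By (G4), there are $O(Y^{d-1}e^{dj})$ relevant lifts.

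Fix one of them, $C'=\mathbb H^n\cap W'$. Choose coordinates with $z_0=\mathbf e_0$ and

$$W'=\operatorname{span}(\mathbf e_0\cosh\rho+\mathbf e_1\sinh\rho,\ \mathbf e_2,\dots,\mathbf e_{k+1}).$$

Parametrise $u$ by the $x\in\mathbb S^d$ for which $z+\nu$ is proportional to $(1,x)$. The Jacobian is $\asymp1$. Let $Q(x)$ and $Q'(x)$ be the values of $q$ on the orthogonal projections of $(1,x)$ to $W$ and $W'$. The function $Q$ has bounded gradient, and $Q\asymp1$ for our $u$. The relation $z'+\nu'=e^s(z+\nu)$ forces $Q'-Q=O(1/L)$.

Writing $x_1=\cos\vartheta$, we have

$$Q'=\big(e^{-\rho}+(1-\cos\vartheta)\sinh\rho\big)^2-x_2^2-\dots-x_{k+1}^2.$$

So $Q'\asymp1$ forces $\vartheta\asymp e^{-\rho/2}$. In that range $\partial_\vartheta(Q'-Q)\gg e^{\rho/2}$. On each meridian, $\vartheta$ is therefore confined to an interval of length $O(e^{-\rho/2}/L)$. The admissible $u$ thus have measure $O(e^{-d\rho/2}/L)$.

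Summing over the lifts and over $j$, the integral of $\mathfrak n$ over the unit ball is $O(Y^{d-1}(1+D^d/L))$. It vanishes unless $y(z_0)\asymp Y$. Integrate over $z_0\in C$ and use (G3). ∎

### Step 5. Conclusion

Since $L\gg T_1X^{-\varepsilon}$,

$$D\lessapprox T^{(2-\alpha)/d},\qquad D^d/L\lessapprox T^{1-\alpha+\beta/d}\le1.$$

By the definition of $F^*$ and Hölder's inequality,

$$\mathcal S(h_L)\ll\frac{P^d}m\sum_Y\int_{T^1M}F^*\,\mathfrak m_Y\le\frac{P^d}m\|F^*\|_4\sum_Y\|\mathfrak m_Y\|_1^{1/2}\|\mathfrak m_Y\|_2^{1/2}.$$

Insert (19) and Lemma 7, and use $NP^d=X$. This gives

$$\mathcal S(h_L)^4\lessapprox X^3L^{d-2}\,\mathcal G(L)\,\mathcal K,\qquad\mathcal K=\max_YY^{-3}\big(1+\min(1,D)Y\big)^{d-1}.$$

Each term of $L^{d-2}\mathcal G(L)$ is a positive power of $L$ times a constant independent of $L$. Since $L\lessapprox T$, (16) gives

$$\mathcal S(h_L)^4\lessapprox X^3T^{d-2-g}\,\mathcal K=(X/T)^4\,T^{\beta-g}\,\mathcal K.$$

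It remains to check that $\mathcal K\lessapprox T^{g-\beta}$.

If $C$ is compact, which includes the point case, only $Y=1$ occurs and $\mathcal K\ll1$. If $C$ is noncompact, then

$$\mathcal K\ll1+T^{(d-4)\beta}\min(1,D)^{d-1}.$$

For $5\le d\le7$ we chose $\beta=g/(d-3)$, so $(d-4)\beta=g-\beta$, as required.

For $d\ge8$ we have $\beta=g$, and it suffices that $d(d-4)g\le(d-1)(\alpha-2)$. Substituting the values of $g$ and $\alpha$, this becomes

$$3d^3-28d^2+38d-4\ge0.$$

The left side is $44$ for $d=8$, is $257$ for $d=9$, and is clearly positive for $d\ge10$.

Thus $\mathcal S(h_L)\lessapprox X/T$ for every $L$, and (18) gives (15). Together with Proposition 3 and (3), this proves Theorems 1 and 2. ∎
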